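\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Alg}{\mathcal A^-}
\newcommand{\cO}{\mathcal O}
\newcommand{\CFm}{\mathit{CF}^-}
\newcommand{\HFm}{\mathit{HF}^-}
\newcommand{\CFa}{\widehat{\mathit{CF}}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\CFAm}{\mathit{CFA}^-}
\newcommand{\CFDm}{\mathit{CFD}^-}
\newcommand{\SpinC}{\mathrm{spin}^c}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Bordered $\HFm$ in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

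\begin{abstract}
We extend the pairing theorem of bordered Heegaard Floer homology from $\HFa$ to $\HFm$, for a separating surface of any genus. The surface is assigned an $A_\infty$ algebra of finite rank over $\FF_2[[U]]$. The two sides are assigned a finitely generated $A_\infty$ module and a finitely generated type $D$ structure, whose box tensor product is $\CFm$ of the closed manifold. A graded version recovers the splitting by $\SpinC$ structures and the relative Maslov gradings.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $\FF=\ZZ/2$ and $R=\FF[[U]]$. For a closed oriented three-manifold $Y$, we write $\CFm(Y)$ for the Heegaard Floer complex \cite{OS1}, completed to a complex over $R$ and summed over all $\SpinC$ structures. The complexes $\CFa(Y)$ and $\mathit{CF}^+(Y)$ are obtained from it by tensoring with $R/U$ and with $R[U^{-1}]/R$.

Suppose that a connected surface $F$ cuts $Y$ into two pieces. The pairing theorem of Lipshitz, Ozsv\'ath and Thurston \cite[Theorem 1.3]{LOT} expresses $\CFa(Y)$ as a tensor product of invariants of the pieces. It does not see the action of $U$, on which the invariants of closed four-manifolds, among others, depend. Bordered theories that retain $U$ have since been developed when $F$ is a torus. In this paper we prove a pairing theorem for $\CFm$ with no restriction on the genus of $F$.

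\subsection{The bordered $\HFm$ package}
Fix a closed, connected, oriented surface $F$ of genus $k\geq1$. A \emph{bordered manifold} is a compact, connected, oriented three-manifold whose boundary is identified with $F$ or with $-F$.

Choose finitely many handlebodies $H_1,\dots,H_r$ with boundary $-F$ that generate all bordered manifolds with that boundary under surgery triads. Proposition~\ref{prop:generate} supplies such a list, and by \cite{Cul} there is one with $r=(2^k+1)(2^{k-1}+1)/3$. From the list and some auxiliary choices on $F$, all made once and for all, we construct a strictly unital $A_\infty$ algebra $\Alg(F)$ over the ring of idempotents $R^r$. As an $R$-module,
\[
\Alg(F)=\bigoplus_{i,j=1}^r\HFa(-H_i\cup_F H_j)\otimes R .
\]

\begin{theorem}\label{thm:D}
A bordered manifold $Y_2$ with boundary $-F$ has a finitely generated, bounded type $D$ structure $\CFDm(Y_2)$ over $\Alg(F)$, whose homotopy type depends only on $Y_2$.
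\end{theorem}

\begin{theorem}\label{thm:A}
A bordered manifold $Y_1$ with boundary $F$ has a right $A_\infty$ module $\CFAm(Y_1)$ over $\Alg(F)$, free of finite rank over $R$, whose homotopy type depends only on $Y_1$.
\end{theorem}

\begin{theorem}\label{thm:pairing}
If $Y=Y_1\cup_FY_2$, there is a homotopy equivalence of complexes over $\FF[[U]]$
\[
\CFm(Y)\simeq\CFAm(Y_1)\boxtimes\CFDm(Y_2).
\]
In particular, the two invariants determine $\HFa(Y)$, and they determine $\HFm(Y)$ and $\mathit{HF}^+(Y)$ with their $U$-actions.
\end{theorem}

Here is the idea. Present $Y_2$ by a Heegaard surface obtained from $F$ by adding handles. A set of attaching circles on $F$ gives one on the larger surface, by adding the belt circles of the handles. We show that, as the handles are pinched off, this operation respects all holomorphic polygon counts. So $Y_2$ defines a module over a category of attaching sets on $F$. Counting polygons on a surface that carries the handles of both $Y_1$ and $Y_2$ gives a map from the tensor product of the two modules to $\CFm(Y)$. This map is an equivalence when $Y_2$ is one of the $H_i$, and the surgery exact triangle extends that conclusion to every $Y_2$.

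There are two obstacles. No fixed amount of pinching works for all powers of $U$; we handle this by taking $U$-adic limits of polygon counts. Also, the two sides require the handles to be pinched in opposite orders. Proposition~\ref{prop:handles}(b) shows that the order makes no difference to the algebra.

\subsection{On gradings}
The surgery triangle mixes $\SpinC$ structures, so the tensor product in Theorem~\ref{thm:pairing} does not visibly split. To recover the gradings we pass to finite covers. Let $G$ be the Heisenberg group of $F$, in the form described in Section~\ref{sec:gradings}.

\begin{theorem}\label{thm:introgr}
Let $k\geq2$. The manifolds $Y_1$ and $Y_2$ have invariant $G$-sets and, for each finite quotient of $G$, invariant graded modules. These satisfy a graded pairing theorem. Together they determine every summand $\HFm(Y,\mathfrak s)$ with its relative Maslov grading.
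\end{theorem}

The precise statement is Theorem~\ref{thm:graded}.

\subsection{Previous work}
For torus boundary, Zemke \cite{Zem2} built a bordered theory for $\HFm$, with a gluing formula, from the link surgery formula of \cite{MO}. Lipshitz, Ozsv\'ath and Thurston \cite{LOTm} constructed invariants over a weighted torus algebra and announced a pairing theorem for them. Hanselman \cite{Han} gave related invariants of knots in terms of immersed curves. We know of no earlier pairing theorem for $\HFm$ along surfaces of higher genus.

Baldwin and Bloom \cite{BB} proved that bordered manifolds are finitely generated under surgery triads, and announced a bordered monopole theory based on this. The plan of forming an algebra from a generating set and proving a pairing theorem by induction over triads is theirs. See also \cite{Cul,Ni}. The view of a bordered manifold as a module over a Fukaya category of a symmetric product is due to Lekili--Perutz and Auroux; see \cite{Aur}. Our use of directed categories and telescopes follows Abouzaid--Seidel, as presented in \cite{GPS}. Section~\ref{sec:moduli} extends Zemke's analysis of one-handles for bigons and triangles \cite[Section 8]{Zem1}. Related stabilization results for polygons appear in \cite{MO,HHSZ}.

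\subsection{Limitations}
The operations on $\Alg(F)$ are defined by counting curves, and we do not give a combinatorial formula for them. The algebra $\Alg(F)/U$ is not the strands algebra of \cite{LOT}, and we do not compare the two. Like \cite{LOT}, we work in characteristic two and with connected boundary.

\subsection{Organization}
Section~\ref{sec:ainf} collects the standard results that we use. Section~\ref{sec:diagrams} contains the topology and Section~\ref{sec:moduli} the analysis. The modules are defined in Section~\ref{sec:modules}. Theorems~\ref{thm:D}--\ref{thm:pairing} are proved in Section~\ref{sec:pairing}. Complexes are ungraded until Section~\ref{sec:gradings}.

\section{$A_\infty$ structures}\label{sec:ainf}

This section recalls the polygon maps, explains how to take limits of them, and fixes conventions for modules.

\subsection{Polygons}
Let $(\Sigma,z)$ be a closed pointed surface of genus $g$. An \emph{attaching set} $\eta$ consists of $g$ disjoint circles in $\Sigma\setminus z$ with connected complement. It determines a handlebody $H_\eta$. A \emph{small translate} of $\eta$ is a small Hamiltonian perturbation in which each circle meets the original twice. A \emph{family} is a countable, totally ordered set of attaching sets in general position, every finite part of which is weakly admissible.

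We use the cylindrical formulation \cite{Lip}, with almost complex structures on $\Sigma\times\Delta$ that preserve both factors. Thus \emph{data} for a family assign to each tuple $\eta_0<\dots<\eta_d$ a complex structure on $\Sigma$ that depends on a $(d+1)$-gon $\Delta$ and on a point of $\Delta$. These choices are translation invariant for $d=1$ and compatible with degenerations of $\Delta$. Data are always taken to be regular. Data for a subfamily extend to the whole family.

Let $\ind\phi$ be the Maslov index of a class $\phi$, that is, its expected dimension for fixed $\Delta$. Counting curves with $\ind\phi=2-d$ and weight $U^{n_z(\phi)}$ gives maps
\[
\mu_d\colon\CFm(\eta_0,\eta_1)\otimes\dots\otimes\CFm(\eta_{d-1},\eta_d)\to\CFm(\eta_0,\eta_d).
\]
We write $x\cdot y$ for the product that $\mu_2$ induces on homology. We use three standard facts.

\smallskip\noindent\textbf{(F1)} The $\mu_d$ satisfy the $A_\infty$ relations \cite{OS3,MO}. An interpolation between two choices of data, parametrized by the multiplihedra, gives an $A_\infty$ functor $\Phi$; see \cite[Section 10e]{Sei} and \cite{MWW}. Its component $\Phi_d$ counts classes of index $1-d$. The map $\Phi_1$ is the usual continuation map, a homotopy equivalence.

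\smallskip\noindent\textbf{(F2)} If $(\eta,\eta')$ is a diagram for a connected sum of copies of $S^1\times S^2$, then $\HFa(\eta,\eta')$ has a unique nonzero class $\Theta$ of top degree, and every class lifts to $\HFm(\eta,\eta')$. A \emph{top cycle} is a cycle in $\CFm$ lifting $\Theta$. If $H_\eta=H_{\eta'}$, then multiplication by $\Theta$ on either side is an isomorphism, and it carries top classes to top classes \cite[Section 9]{OS1}.

\smallskip\noindent\textbf{(F3)} A \emph{triad} consists of three attaching sets whose first $g-1$ circles are small translates of each other, and whose last circles lie in a punctured torus disjoint from these and meet pairwise once. A triad can be ordered $\beta_0<\beta_1<\beta_2$ so that the top generators satisfy $\mu_2(\Theta_{01},\Theta_{12})=0$. Then for any $\delta<\beta_0$ the complex $\bigoplus_{i=0}^2\CFm(\delta,\beta_i)$, with differential
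\[
\mu_1+\mu_2(\cdot,\Theta_{01})+\mu_2(\cdot,\Theta_{12})+\mu_3(\cdot,\Theta_{01},\Theta_{12}),
\]
is acyclic. The first assertion is in \cite[Section 9]{OS2}. The second is proved modulo $U$ in \cite[Section 4]{OS3}, and follows over $R$ by Nakayama's lemma.

\subsection{Limits}\label{sec:limits}
Let $J^\nu$ be a sequence of data for a family. There are countably many structure constants, and $R$ is compact in the $U$-adic topology. So we can pass to a subsequence along which they all converge. The limits satisfy the $A_\infty$ relations, since each relation involves finitely many constants. We call this \emph{passing to the limit}. Any countable collection of functors and cycles depending on $\nu$ can be made to converge at the same time.

Each finite part of the limit agrees modulo $U$ with the structure given by $J^\nu$ for all large $\nu$. We also arrange that the resulting identification of each homology group modulo $U$ with $\HFa$ is eventually independent of $\nu$. A map of finitely generated free complexes over $R$ is a quasi-isomorphism if and only if its reduction modulo $U$ is. Hence (F2) and (F3) persist in the limit, and limits of continuation maps are quasi-isomorphisms.

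\subsection{Modules over directed categories}
Let $\cO$ be a strictly unital $A_\infty$ category with objects $1,2,\dots$. Suppose that $\hom(s,t)$ is free of finite rank over $R$ for $s<t$, is $R\cdot1_t$ for $s=t$, and is zero for $s>t$. We compose from left to right. All modules will be strictly unital, with values free over $R$. The tensor product of a right module $N$ and a left module $M$ is the bar complex
\[
N\otimes_\cO M=\bigoplus_{t_0<\dots<t_d}N(t_0)\otimes\hom(t_0,t_1)\otimes\dots\otimes\hom(t_{d-1},t_d)\otimes M(t_d).
\]
Since $R$ is a principal ideal domain, a quasi-isomorphism of free complexes is a homotopy equivalence. The length filtration gives the same conclusion for modules, as in \cite[Section 1]{Sei}. The Yoneda lemma gives
\[
N\otimes_\cO\hom(\cdot,t)\simeq N(t),\qquad\Hom_\cO(\hom(\cdot,t),M)\simeq M(t).
\]

\section{Heegaard diagrams for bordered manifolds}\label{sec:diagrams}

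We first fix models for the surfaces obtained from $F$ by adding handles. We then describe the moves relating diagrams on them, and prove the generation result.

\subsection{The surfaces}
Fix $z\in F$ and a small closed sector $V$ with vertex $z$. Fix an area form $d\kappa$ on $F\setminus z$ for which $F\setminus V$ has infinite area. Inside $V$ choose disjoint closed disks converging to $z$, with centers $p_1,q_1,p_2,q_2,\dots$. Join the disks to $z$ by radial arcs in $V$ that meet only at $z$. The arcs are needed only in Section~\ref{sec:gradings}.

For a finite set $I$ of indices, form $\Sigma_I$ as follows. For each $j\in I$, blow up the \emph{feet} $p_j$ and $q_j$ to circles, and identify these to one circle $a_j$. After adding an exact form, we may assume that $\kappa$ extends across $a_j$ as $\rho\,d\vartheta$, where $a_j=\{\rho=0\}$. Let $A_j$ be a thin closed annulus about $a_j$. We identify the complement of $A_j$ in the two blown-up disks with the two punctured disks. Thus, if $K\cap I=\emptyset$, the complement in $\Sigma_I$ of the feet indexed by $K$ is an open subset of $\Sigma_{I\cup K}$.

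We require every attaching set on $\Sigma_I$ to miss the disks with index outside $I$, and to be \emph{exact}: $\kappa$ integrates to zero on each circle. Periodic domains with $n_z=0$ then have area zero, so weak admissibility is automatic.

Exactness is easy to arrange. Suppose that both sides of a circle in a diagram are adjacent to the region containing $z$. A finger move into that region changes the integral of $\kappa$ by any desired amount and creates no intersections. So every handlebody has an exact attaching set. The same argument applies to triads, if we make the finger moves before taking translates.

To each attaching set $\eta$ assign a generic small vector $(c,c')$, and let $a_j(\eta)\subset A_j$ be the circle $\rho=\epsilon_j(c\cos\vartheta+c'\sin\vartheta)$, where $\epsilon_j$ is the width of $A_j$. Two such circles meet in two points $\theta^\pm$ and bound two thin bigons from $\theta^+$ to $\theta^-$. If $\eta$ lies on $\Sigma_I$, its \emph{stabilization} on $\Sigma_{I\cup K}$ is
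\[
S\eta=\eta\cup\{a_j(\eta)\}_{j\in K}.
\]
It is assigned the same vector as $\eta$. For a generator $x$, let $Sx=x\times\theta^+\times\dots\times\theta^+$. The set $K$ will be clear from the context.

\subsection{Diagrams and moves}
A \emph{diagram} is a pair $(I,\beta)$, where $\beta$ is an attaching set on $\Sigma_I$. It represents the bordered manifold obtained from $H_\beta$ by attaching two-handles along the $a_j$, $j\in I$. The cocores of these handles are arcs from $p_j$ to $q_j$ with exterior $H_\beta$. Conversely, any system of framed arcs with these endpoints, whose exterior is a handlebody, gives a diagram. Every bordered manifold has one.

Suppose that $(I_1,\beta_1)$ and $(I_2,\beta_2)$ represent $Y_1$ and $Y_2$, with $I_1\cap I_2=\emptyset$. Tubing $F$ along both systems of arcs shows that
\begin{equation}\label{eq:glued}
(\Sigma_{I_1\cup I_2},S\beta_1,S\beta_2)\text{ is a Heegaard diagram for }Y_1\cup_FY_2.
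\end{equation}

A \emph{move} replaces $(I,\beta)$ by $(I\cup K,\beta^+)$ in one of two ways:
\begin{itemize}
\item $K=\emptyset$ and $H_{\beta^+}=H_\beta$; or
\item $K=\{j\}$, and $H_{\beta^+}$ is obtained from $H_\beta$ by drilling out a boundary-parallel arc from $p_j$ to $q_j$, with any framing.
\end{itemize}
In both cases $(S\beta,\beta^+)$ is a diagram for a connected sum of copies of $S^1\times S^2$.

\begin{proposition}\label{prop:moves}
Two diagrams for the same bordered manifold are connected by moves and their inverses. Any finite set of indices not used by either diagram can be avoided.
\end{proposition}
\begin{proof}
By the Reidemeister--Singer theorem and the uniqueness of spines up to slides \cite{Sch}, the two arc systems are related by adding or deleting trivial arcs, by slides, and by isotopies in which the endpoints move in $F$. A pure surface braid is a product of braids in which one strand moves. Hence the slides and isotopies can be broken into steps of the following kind: one arc $\tau$ is properly isotoped, in the exterior $X$ of the others, to an arc $\tau'$ ending at an unused pair of feet.

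To realize such a step, take a parallel copy of $\tau$. Drag its ends in a collar of $\partial X$, avoiding $\tau$, until it is isotopic to $\tau'$ relative to its endpoints. Each of the two arcs is now boundary-parallel in the exterior of the other. So adding $\tau'$ is a move, and then deleting $\tau$ is an inverse move. The framing of $\tau'$ is arbitrary, so changes of framing are covered too.
\end{proof}

\subsection{Generation}
A \emph{surgery triad} consists of three fillings of a knot exterior along slopes that meet pairwise once. A class of bordered manifolds is \emph{closed} if, whenever it contains two members of a surgery triad, it contains the third. A list \emph{generates} if the only closed class containing it is the class of all bordered manifolds with the given boundary. The next result is due to Baldwin and Bloom \cite{BB}. Since their paper is unpublished, we give a proof.

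\begin{proposition}\label{prop:generate}
There is a finite generating list of handlebodies.
\end{proposition}
\begin{proof}
Let $Q$ be the planar surface formed by attaching $k$ bands side by side to a disk. Identify the boundary of $H=Q\times[0,1]$ with $-F$. For each nonempty set of bands there is a simple closed curve in $Q$, unique up to isotopy, that runs once over each of those bands and over no others.

Given a collection of disjoint nonempty sets of bands, place the corresponding curves at different heights, in some fixed order. Perform surgery with coefficient $+1$ relative to $Q$. Each surgery changes the parametrization of the boundary by a Dehn twist, so the result is a handlebody. Let $\mathcal C$ be a closed class containing these finitely many handlebodies.

Call a link in $H$ \emph{good} if all integer surgeries on it lie in $\mathcal C$. Every bordered manifold is an integer surgery on a link in $H$, so we must show that every link is good.

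Suppose that a link meets a ball in a rational tangle. Write $L_v$ for the link whose tangle has slope $v$, a primitive vector in $\ZZ^2$ up to sign. We claim:
\begin{itemize}
\item[$(*)$] If the two strands of $L_v$ lie on different components and $\det(v,e)=\pm1$, then whenever two of $L_v$, $L_{v+2e}$, $L_e$ are good, so is the third.
\end{itemize}
Indeed, encircle the two strands by an unknot. Surgery on it with coefficient $\infty$ gives $L_v$, and with a suitable coefficient $\pm1$ gives $L_{v+2e}$. For coefficient $0$, slide one component over the other and cancel the latter against the unknot. This gives the band sum $L_e$. As the framings of $L_v$ range over all integers, so do those of the other two links. This proves $(*)$. It has three consequences.
\begin{enumerate}
\item If a smoothing of a crossing between different components is good, then changing that crossing preserves goodness. Take $v=(1,1)$ and $e=(-1,0)$ or $(0,-1)$.
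\item If both smoothings of a self-crossing are good, so is the link. One smoothing, say $v=(0,1)$, has its strands on different components. Taking $e=(1,0)$ shows that $L_{(2,1)}$ is good. Taking $e=(-1,-1)$ then shows that $L_{(1,1)}$ is good.
\item If both strands of $L_e$ lie on one component, we can choose $v$ so that this component is split in two in both $L_v$ and $L_{v+2e}$. Goodness of these two links implies goodness of $L_e$.
\end{enumerate}

We first reduce to links that pass over each band at most once. Induct on the total number $w$ of passes. For fixed $w$, induct downward on the number of components that make a pass. If a component makes two or more passes, bring two of its strands together over the central disk and apply (3), so that both new components make a pass. Otherwise, if two components pass over the same band, slide one over the other. For each choice of framings, this gives a surgery description with smaller $w$.

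Now consider a link that passes over each band at most once, and induct on the number of crossings in its projection to $Q$. By (1) and (2), we may assume that the components project to simple closed curves, stacked in the chosen order. Using the triads $(\infty,n,n+1)$, it suffices to treat the coefficients $\infty$ and $+1$. Components that pass over no band are split unknots and can be blown down. What remains is on our list.
\end{proof}

From now on, fix any generating list of handlebodies $H_1,\dots,H_r$.

\begin{corollary}\label{cor:resolve}
Let $Y_2$ be bordered with boundary $-F$, and let $I_1$ be a finite set of indices. There is a set $I_2$ disjoint from $I_1$, and there are handlebodies $W_1,\dots,W_n$ bounded by $\Sigma_{I_2}$, such that $W_n$ represents $Y_2$ and each $W_\ell$ either represents some $H_i$ or forms a triad with two earlier handlebodies.
\end{corollary}
\begin{proof}
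Say that a link $L\subset Y$ \emph{resolves} $Y$ if there is a finite sequence of fillings of its exterior, ending with the trivial one, with the following property. Each term is either some $H_i$, or forms a surgery triad with two earlier terms along a component of $L$.

Manifolds with a resolving link form a closed class. Indeed, let $(Y,Y',Y'')$ be a surgery triad along a knot in $Y$. Isotope resolving links for $Y'$ and $Y''$ into the knot exterior and off each other. Their union with the knot resolves $Y$.

So $Y_2$ has a resolving link $L$. Take a Heegaard splitting of the exterior of $L$ that separates $F$ from the boundary tori, and present the side containing $F$ by arcs with indices outside $I_1$. Each filling of the other side is a handlebody. That side is a boundary sum of thickened tori and a handlebody, so each surgery triad in the sequence gives a triad as in (F3).
\end{proof}

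\section{Moduli spaces and handles}\label{sec:moduli}

In this section we compare polygon counts before and after stabilization. We then deduce the effect of a move on $\HFa$.

\subsection{Pinching the handles}
Data on $\Sigma_I$ will always be constant on the unused disks. We also take them generic, so that each rigid curve meets $\{p_j,q_j\}\times\Delta$ transversely and over distinct points of $\Delta$, for all $j\notin I$.

Fix a family on $\Sigma=\Sigma_I$ with data $J$, and a finite set $K$ disjoint from $I$. Let $\Sigma^*$ be the complement in $\Sigma$ of the feet indexed by $K$. A sequence $J^\nu$ of data for the stabilized family \emph{tends to $J$} if, for each tuple, it converges to $J$ with all derivatives on compact subsets of $\Sigma^*$, uniformly in the polygon. A sequence of interpolations \emph{tends to $J$} if it converges in this sense to the constant interpolation. Nothing is required inside the handles.

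Such sequences of data exist: extend $J$ over the handles from larger and larger subsets of $\Sigma^*$, and perturb. Any two are joined by interpolations tending to $J$, since complex structures can be interpolated convexly using Beltrami coefficients.

\begin{proposition}\label{prop:handles}
The following hold in the $U$-adic topology.
\begin{enumerate}
\item[(a)] If $J^\nu$ tends to $J$, then $\mu^\nu_d(Sx_1,\dots,Sx_d)\to S\mu_d(x_1,\dots,x_d)$.
\item[(b)] For interpolations tending to $J$, we have $\Phi^\nu_1(Sx)\to Sx$, and $\Phi^\nu_d(Sx_1,\dots,Sx_d)\to0$ for $d\geq2$.
\end{enumerate}
Both statements hold separately for each class of polygons on $\Sigma$.
\end{proposition}
\begin{proof}
Fix a tuple and work modulo a fixed power of $U$. By admissibility, only finitely many classes can contribute.

\textbf{Step 1.} \emph{The index.} A class $\phi'$ with inputs $Sx_1,\dots,Sx_d$ restricts over $\Sigma^*$ to a class $\phi$ on $\Sigma$. Suppose that $\ell$ of the new coordinates of its output are $\theta^-$. We claim that
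\begin{equation}\label{eq:index}
\ind\phi'=\ind\phi+\ell.
\end{equation}
Cap off $A_j$ to a sphere, whose poles correspond to $p_j$ and $q_j$. Let $\psi_j$ be the class induced there, and let $n_j$ be the sum of its multiplicities at the poles. Then $\ind\phi'=\ind\phi+\sum_j(\ind\psi_j-2n_j)$.

There is a class with the same corners as $\psi_j$ that misses the poles. It is built from thin triangles, together with one thin bigon if the output is $\theta^-$, and its index is $0$ or $1$ accordingly. It differs from $\psi_j$ by a combination of disks bounded by the circles $a_j(\eta)$. Each such disk has index two and contains one pole. This proves \eqref{eq:index}.

\textbf{Step 2.} \emph{Compactness.} Suppose that $\phi'$ has a holomorphic representative for infinitely many $\nu$, for data or interpolations tending to $J$. The projections of these curves to $\Sigma_{I\cup K}$ preserve orientation. So their areas over compact subsets of $\Sigma^*$ are bounded in terms of $\phi$. Their topology is bounded in terms of $\phi'$. Target-local Gromov compactness \cite{Fish} gives, level by level, limiting $J$-holomorphic curves over $\Sigma^*$. These have locally finite area, and $J$ is an integrable product near the feet, so they extend across the feet by Bishop's removal theorem. Multiplicities at generic points are preserved, so we obtain a broken representative of $\phi$. This is the weak limit used in \cite{Zem1}.

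By regularity of $J$, a polygon in the limit with $d'\geq2$ inputs has index at least $2-d'$. A nonconstant strip has index at least one. A component lying over a single point of $\Delta$ has as its domain a positive multiple of $[\Sigma]$, and contributes at least two. Adding these up, we find that
\begin{equation}\label{eq:bound}
\ind\phi\geq2-d,\qquad\text{or}\qquad d=1\text{ and }\phi=0.
\end{equation}
Moreover, if $\ind\phi=2-d$, the limit is a single rigid curve.

\textbf{Step 3.} \emph{Proof of (b), and reduction of (a).} The map $\Phi_d^\nu$ counts classes with $\ind\phi'=1-d$. For large $\nu$, \eqref{eq:index} and \eqref{eq:bound} force $d=1$, $\phi=0$ and $\ell=0$. Then $\phi'$ is a nonnegative periodic domain supported in the annuli, so it is zero. Only the constant strip remains, which proves (b).

The map $\mu^\nu_d$ counts classes with $\ind\phi'=2-d$. If $\ell>0$, then for large $\nu$ we must have $d=1$, $\phi=0$ and $\ell=1$. So $\phi'$ is one of the two thin bigons in some $A_j$, and their contributions cancel. Thus $\mu^\nu_d$ preserves the image of $S$.

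Given two sequences tending to $J$, join them by interpolations tending to $J$. By (b), the functor equation says that their operations on the image of $S$ agree for large $\nu$. It therefore suffices to prove (a) for one sequence. We may add the handles one at a time and take a diagonal sequence, so assume that $K=\{j\}$.

\textbf{Step 4.} \emph{Gluing.} Choose generic data for the circles $a_j(\eta)$ on the sphere, constant near the poles. Let $J^\nu$ be the connected sum of these data with $J$ along two necks of length $\nu$, slightly perturbed to be regular.

Let $\ind\phi=2-d$ and $\ell=0$. A limit of $J^\nu$-holomorphic curves consists of a rigid representative $u$ of $\phi$ over a polygon $\Delta$, and a possibly broken curve in $S^2\times\Delta$. The latter meets the poles over the finite sets $D_p,D_q\subset\Delta$ over which $u$ meets the feet. These sets are disjoint and lie in the interior of $\Delta$.

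A sphere bubble would give a point of $D_p\cap D_q$. A disk bubble would give a point of $D_p\cup D_q$ on $\partial\Delta$. A strip that broke off would be a thin bigon, and would leave a component of negative expected dimension. So the second curve is a holomorphic map $v\colon\Delta\to S^2$, with all corners at $\theta^+$, for which the preimages of the poles are $D_p$ and $D_q$.

Such maps are rigid by Step 1, and they are regular. All intersections with the feet and the poles are transverse. By the gluing theorem for connected sums (\cite[Appendix A]{Lip}, \cite[Section 5]{OS5}), each pair $(u,v)$ is the limit of exactly one $J^\nu$-holomorphic curve. It remains to show that for each $u$ the number of maps $v$ is odd.

\textbf{Step 5.} \emph{The count on the sphere.} Vary $\Delta$, the data, and the disjoint sets $D_p,D_q$ in a generic one-parameter family. As above, the only degenerations are breakings of thin bigons, and these come in pairs. So the parity is constant.

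Degenerate $\Delta$ into triangles without marked points and strips with one marked point each. By the index formula, all the new corners are $\theta^+$. Each triangle contributes one, since $\theta^+\cdot\theta^+=\theta^+$ in the annulus.

For a strip, use the standard complex structure. Let $B_1,B_2$ be the thin bigons, and let $C$ be the bigon containing the relevant pole. The possible domains are $C+B_1$ and $C+B_2$. Modulo translation, each has an interval of representatives, namely the Riemann maps onto a slit disk. Consider the distance of the preimage of the pole from one side of the strip. As the slit shrinks, this distance tends to $0$ in one family and to $1$ in the other. As the slit reaches $\theta^-$, it tends in both families to the value given by $C$. So each generic distance is attained an odd number of times.
\end{proof}

We will also need to stabilize a sequence. Given data $J^\nu$ on $\Sigma_I$, apply (a) to each term separately. Choose data on $\Sigma_{I\cup K}$ so far along a sequence tending to $J^\nu$ that, for the first $\nu$ tuples, the identity in (a) holds modulo $U^\nu$ and the data are within $1/\nu$ of $J^\nu$, in $C^\nu$, on the $\nu$th set of a compact exhaustion of $\Sigma^*$. We say that the new sequence \emph{shadows} $J^\nu$. In the limit, $S$ commutes strictly with all the $\mu_d$. If $J^\nu$ tends to some $J$ on a subfamily stabilized from $F$, then so does the shadowing sequence.

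\subsection{Cancellation}
Modulo $U$, Proposition~\ref{prop:handles} gives a map $S_*\colon\HFa(\eta,\eta')\to\HFa(S\eta,S\eta')$. It respects products by (a), and by (b) it does not depend on the order in which the handles are added. It is a composite of the one-handle maps of \cite{OS4} and \cite[Section 8]{Zem1}. In particular, it does not depend on $J$, and it carries top classes to top classes. The following is the cancellation of a one-handle and a two-handle \cite{OS4}, in the form we need.

\begin{lemma}\label{lem:cancel}
Let $(I,\beta)\to(I\cup K,\beta^+)$ be a move, and let $\delta$ be an attaching set on $\Sigma_I$. Then the map
\[
\HFa(\delta,\beta)\to\HFa(S\delta,\beta^+),\qquad x\mapsto S_*x\cdot\Theta,
\]
is an isomorphism.
\end{lemma}
\begin{proof}
For $K=\emptyset$ this is (F2). Let $K=\{j\}$. By (F2) and the properties of $S_*$, we may replace $\beta$ and $\beta^+$ by any attaching sets for the same handlebodies. Let $b$ be the boundary of a disk of parallelism for the drilled arc, so that $b$ crosses $A_j$ once. Choose $\beta$ disjoint from $b$, and make these curves exact by finger moves. Let $\beta^+$ consist of $b$ and a very small translate of $\beta$.

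The circle $a_j(\delta)$ meets $\beta^+$ in one point. So passing to nearest points gives a bijection between the generators of $(\delta,\beta)$ and those of $(S\delta,\beta^+)$. It is realized by unions of small triangles, each with one holomorphic representative. Any other nonnegative class with these inputs leaves the thin regions between translates. We may take the thin regions to have arbitrarily small area, so such a class has greater area. Hence the map is triangular for the action filtration, as in \cite[Section 9]{OS1}, and is an isomorphism.
\end{proof}

\section{The modules}\label{sec:modules}

We now define the invariants as modules over a directed category. They will be replaced by finite models in Section~\ref{sec:finite}.

\subsection{Definition of the modules}
Let $\eta_i$ be an attaching set for $H_i$ that misses $V$. For $t=1,2,\dots$, let $\gamma_t$ be a generic small translate of $\eta_i$, where $i\equiv t\pmod r$. Choose these so that translates of the same $\eta_i$ are also small translates of one another. Fix data $J$ for the family $\gamma_1<\gamma_2<\cdots$. Let $\cO$ be the directed category with $\hom(s,t)=\CFm(\gamma_s,\gamma_t)$ for $s<t$. Let $\Theta_t\in\hom(t,t+r)$ be the top generator. A module is \emph{local} if every $\Theta_t$ acts on it by a quasi-isomorphism.

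\begin{definition}
Let $(I,\beta)$ be a diagram for $Y_2$, in general position with respect to the $S\gamma_t$. Choose data $J^\nu$ for the family $S\gamma_1<S\gamma_2<\dots<\beta$ that tend to $J$ on the $S\gamma_t$, and pass to the limit. The left module $M_\beta$ has $M_\beta(t)=\CFm(S\gamma_t,\beta)$, with operations
\[
(x_1,\dots,x_d,y)\mapsto\mu_{d+1}(Sx_1,\dots,Sx_d,y).
\]
If $(I,\beta)$ is a diagram for $Y_1$, place $\beta$ first instead. This gives a right module $N_\beta$ with $N_\beta(t)=\CFm(\beta,S\gamma_t)$.
\end{definition}

The module relations follow from Proposition~\ref{prop:handles}(a). Both modules are local by (F2).

\subsection{Invariance}
\begin{theorem}\label{thm:invariance}
The homotopy types of $M_\beta$ and $N_\beta$ depend only on the bordered manifolds.
\end{theorem}
\begin{proof}
We treat $M_\beta$. The other case follows by reversing the orientation of the surface.

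Given two convergent sequences of data for the same diagram, join them by interpolations that tend to $J$ on the $S\gamma_t$, and pass to the limit. By Proposition~\ref{prop:handles}(b), the functor equation says that the maps $\Phi_{d+1}(Sx_1,\dots,Sx_d,y)$ form a module homomorphism. It is a quasi-isomorphism by (F1).

Next consider a move from $\beta$ to $\beta^+$. Choose data for the family $S\gamma_1<S\gamma_2<\dots<S\beta<\beta^+$ which, on the subfamily omitting $\beta^+$, shadow the data defining $M_\beta$. In the limit, $S$ is a strict homomorphism $M_\beta\to M_{S\beta}$. Inserting a top cycle as the last input gives a homomorphism $M_{S\beta}\to M_{\beta^+}$. The composite is a quasi-isomorphism by Lemma~\ref{lem:cancel}. Proposition~\ref{prop:moves} completes the proof.
\end{proof}

We may therefore write $M(Y_2)$ and $N(Y_1)$.

\section{The pairing theorem}\label{sec:pairing}

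We first identify the modules of the generating handlebodies. We then prove the pairing theorem over $\cO$, and finally pass to finite models.

\subsection{The generating handlebodies}
For $1\leq i\leq r$, let $T_i$ be the mapping telescope of the sequence of left modules
\[
\hom(\cdot,i)\to\hom(\cdot,i+r)\to\hom(\cdot,i+2r)\to\cdots,
\]
where the maps are given by the $\Theta_t$. By the Yoneda lemma, $N\otimes_\cO T_i$ is the homotopy colimit of the complexes $N(i+nr)$, and $\Hom_\cO(T_i,M)$ is the homotopy limit of the complexes $M(i+nr)$. So for local modules we have quasi-isomorphisms
\begin{equation}\label{eq:telescope}
N(i)\to N\otimes_\cO T_i,\quad w\mapsto w\otimes1_i,\qquad\text{and}\qquad\Hom_\cO(T_i,M)\to M(i).
\end{equation}

\begin{lemma}\label{lem:base}
Let $(I,\beta)$ represent $H_i$, and let $I_1$ be disjoint from $I$. There is a homotopy equivalence $T_i\to M_\beta$ with the following property. If $e\in M_\beta(i)$ is the image of $1_i$, then for every attaching set $\delta$ on $\Sigma_{I_1}$ the map
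\[
\HFa(\delta,S\gamma_i)\to\HFa(S\delta,S\beta),\qquad x\mapsto S_*x\cdot S_*e,
\]
is an isomorphism. Here the target is computed on $\Sigma_{I_1\cup I}$.
\end{lemma}
\begin{proof}
We first find classes $e_t\in\HFa(S\gamma_t,\beta)$, for $t\equiv i\pmod r$, with two properties:
\begin{enumerate}
\item $S_*\Theta_t\cdot e_{t+r}=e_t$;
\item $x\mapsto S_*x\cdot S_*e_t$ is an isomorphism for every $\delta$ on $\Sigma_{I_1}$, and likewise with $I_1$ replaced by $\emptyset$.
\end{enumerate}
For the diagram $(\emptyset,\eta_i)$, the top classes will do, by (F2). Connect this diagram to $(I,\beta)$ by moves and inverse moves that avoid $I_1$. For each move, write $c$ for the isomorphisms of Lemma~\ref{lem:cancel}, both for the move itself and for its stabilization by $I_1$. The properties of $S_*$ and associativity give
\[
c(S_*x\cdot S_*e_t)=S_*x\cdot S_*c(e_t).
\]
So (1) and (2) hold for the $e_t$ if and only if they hold for the $c(e_t)$. Transporting the top classes along the moves gives the required classes.

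The pair $(S\gamma_i,\beta)$ represents the double of a handlebody, so $e_i$ lifts to a cycle $e\in M_\beta(i)$. Since $M_\beta$ is local, the other $e_t$ have lifts that satisfy (1) up to boundaries. These cycles and boundaries define a map $T_i\to M_\beta$. On homology at the object $s$, it is the direct limit of the maps $H_*\hom(s,t)\to H_*M_\beta(s)$ given by multiplication by $e_t$. For $t>s$, these are isomorphisms by (2), applied to $\delta=\gamma_s$, and Nakayama's lemma.
\end{proof}

\subsection{The pairing map}
\begin{theorem}\label{thm:bar}
There is a homotopy equivalence $N(Y_1)\otimes_\cO M(Y_2)\simeq\CFm(Y_1\cup_FY_2)$. Moreover, $M(Y_2)$ is homotopy equivalent to a finite iterated mapping cone of the modules $M(H_i)$.
\end{theorem}
\begin{proof}
Fix a diagram $(I_1,\alpha)$ for $Y_1$, and take $I_2$ and $W_1,\dots,W_n$ from Corollary~\ref{cor:resolve}. Form a finite family $\mathcal B$ on $\Sigma_{I_2}$ as follows. It contains an attaching set for each $W_\ell$ and, for each triad in the corollary, three further attaching sets arranged as in (F3).

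\textbf{Step 1.} \emph{Construction of the map.} Choose data $J_1^\nu$ on $\Sigma_{I_1}$ defining $N=N_\alpha$. Choose data $J_2^\nu$ on $\Sigma_{I_2}$, for the $S\gamma_t$ followed by $\mathcal B$, defining all the $M_\beta$ with $\beta\in\mathcal B$. On $\Sigma_{I_1\cup I_2}$, consider the family
\[
S\alpha<S\gamma_1<S\gamma_2<\dots<S\mathcal B .
\]
Choose data $L^\nu_1$, for the subfamily omitting $S\mathcal B$, that shadow $J_1^\nu$. Choose data $L^\nu_2$ for the whole family that shadow $J_2^\nu$ on the subfamily omitting $S\alpha$. We take $L_2^\nu$ to be independent of $\nu$ on the pairs $(S\alpha,S\beta)$.

Both sequences tend to $J$ on the $S\gamma_t$. Join $L_1^\nu$ to the restriction of $L_2^\nu$ by interpolations that also tend to $J$ there. Pass to the limit. Write $\Phi$ for the limiting functor and $\mu$ for the limiting operations of $L_2^\nu$.

The operations $\mu$ make $N'(t)=\CFm(S\alpha,S\gamma_t)$ into a right $\cO$-module. By Proposition~\ref{prop:handles}(b), the formula
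\[
f(w,x_1,\dots,x_d)=\Phi_{d+1}(Sw,Sx_1,\dots,Sx_d)
\]
defines a module homomorphism $N\to N'$. For $\beta\in\mathcal B$, define
\begin{gather*}
\Psi_\beta\colon N\otimes_\cO M_\beta\to\CFm(S\alpha,S\beta),\\
\Psi_\beta(w\otimes x_1\otimes\dots\otimes x_d\otimes y)=\sum_{h=0}^d\mu\bigl(f(w,x_1,\dots,x_h),Sx_{h+1},\dots,Sx_d,Sy\bigr).
\end{gather*}
This is a chain map, by the $A_\infty$ relations for $\mu$ and $f$ and because $S$ commutes strictly with the operations on $\Sigma_{I_2}$. Let $C_\beta$ be its mapping cone. We show that every $C_\beta$ is acyclic.

\textbf{Step 2.} \emph{The generators.} Suppose that $\beta$ represents $H_i$. By Lemma~\ref{lem:base} and \eqref{eq:telescope}, the map $w\mapsto w\otimes e$ is a quasi-isomorphism $N(i)\to N\otimes_\cO M_\beta$. Its composite with $\Psi_\beta$ is
\[
w\mapsto\mu_2(\Phi_1(Sw),Se).
\]
This is a map of finitely generated free complexes. Modulo $U$, it induces the isomorphism of Lemma~\ref{lem:base} for $\delta=\alpha$. Hence $C_\beta$ is acyclic.

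\textbf{Step 3.} \emph{Induction.} Consider twisted complexes $X$ in $\mathcal B$ of two kinds: two attaching sets for one handlebody, joined by a top cycle; or a triad, with its two top generators. The stabilization $SX$ is of the same kind. Inserting these cycles after the last input defines a module $M_X$, a complex $\CFm(S\alpha,SX)$, and a map
\[
\Psi_X\colon N\otimes_\cO M_X\to\CFm(S\alpha,SX).
\]
This is a chain map for the same reason as before.

By (F2) and (F3), the target is acyclic, and so is every $M_X(t)$. Thus the source is acyclic, and therefore so is the cone of $\Psi_X$. This cone is filtered, and the quotients are the $C_\beta$ for the two or three members $\beta$ of $X$. If all but one of these are acyclic, the remaining one is too. By Step 2 and induction along $W_1,\dots,W_n$, every $C_\beta$ is acyclic.

Take $\beta$ to be an attaching set for $W_n$. Then \eqref{eq:glued} and Theorem~\ref{thm:invariance} give the first assertion. For a triad, acyclicity of $M_X$ says that each of its three modules is homotopy equivalent to the cone of a map between the other two. So the same induction gives the second assertion.
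\end{proof}

\subsection{Completion of the proof of the pairing theorem}\label{sec:finite}
Let $P_i=M_{\eta_i}$, and let $\mathcal E$ be the differential algebra of endomorphisms of $\bigoplus_iP_i$, composed from left to right. By Lemma~\ref{lem:base} and \eqref{eq:telescope}, the complex $\Hom_\cO(P_i,P_j)$ is quasi-isomorphic to $\CFm(\gamma_i,\eta_j)$. Both are torsion-free, so
\[
H_*(\mathcal E/U)\cong\bigoplus_{i,j}\HFa(-H_i\cup_FH_j).
\]
As an $R$-module, $\mathcal E$ is a product of copies of $R$, so it is isomorphic to $(\mathcal E/U)[[U]]$. Choose a contraction of $\mathcal E/U$ onto its homology, compatible with the idempotents and units. The perturbation lemma converges $U$-adically, and turns this into a contraction of $\mathcal E$ onto a complex with underlying module $H_*(\mathcal E/U)\otimes R$.

\begin{definition}
The algebra $\Alg(F)$ is $H_*(\mathcal E/U)\otimes R$, with the $A_\infty$ structure transferred from $\mathcal E$ along this contraction.
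\end{definition}

\begin{proof}[Proof of Theorems~\ref{thm:D}, \ref{thm:A} and~\ref{thm:pairing}]
The homotopy equivalence $\Alg(F)\to\mathcal E$ induces an equivalence between the homotopy categories of twisted complexes \cite[Section 3]{Sei}. Twisted complexes over $\mathcal E$ are the iterated cones of the $P_i$. So by Theorem~\ref{thm:bar} there is a twisted complex over $\Alg(F)$ corresponding to $M(Y_2)$. By Theorem~\ref{thm:invariance}, it is determined by $Y_2$ up to homotopy equivalence. A twisted complex is a finitely generated type $D$ structure whose structure map is strictly triangular, and hence bounded. Call it $\CFDm(Y_2)$.

The complex $\bigoplus_iN(Y_1)\otimes_\cO P_i$ is a right module over $\mathcal E$, and hence over $\Alg(F)$. Its homotopy type depends only on $Y_1$. By \eqref{eq:telescope}, it is homotopy equivalent as a complex to $\bigoplus_iN(Y_1)(i)$, which is free of finite rank. Transfer the module structure to that complex, and call the result $\CFAm(Y_1)$.

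The functor $N(Y_1)\otimes_\cO(\cdot)$ commutes with mapping cones. On a twisted complex of the $P_i$, it is therefore the box tensor product with $\bigoplus_iN(Y_1)\otimes_\cO P_i$. Consequently
\[
\CFAm(Y_1)\boxtimes\CFDm(Y_2)\simeq N(Y_1)\otimes_\cO M(Y_2)\simeq\CFm(Y).\qedhere
\]
\end{proof}

\section{Gradings}\label{sec:gradings}

We now prove Theorem~\ref{thm:introgr}. As in \cite{LOT}, the gradings take values in sets with an action of a non-commutative group. Assume that $k\geq2$. Whenever a diagram $(I,\beta)$ is used to define a grading, we take $\beta$ to miss the arcs joining the unused disks to $z$. Every handlebody has such an exact attaching set, by finger moves as before.

\subsection{Grading sets}
Let $G_I$ be the fundamental group of the bundle of Lagrangian planes over $\Sym^g(\Sigma_I\setminus z)$, where $g=k+|I|$. Put $G=G_\emptyset$. The base has fundamental group $H_1(\Sigma_I)$, and $c_1=n_z$ on spheres in $\Sym^g(\Sigma_I)$ \cite[Section 2]{OS1}. So $G_I$ is a central extension of $H_1(\Sigma_I)$ by an infinite cyclic group $\langle\lambda\rangle$.

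The torus $\TT_\eta$ lifts to the bundle by its tangent planes. After choosing a path to the basepoint, we obtain a subgroup $P(\eta)\subset G_I$. Let $x$ be a generator of $(\eta,\eta')$. Choose a path $u$ in $\TT_\eta$ from its basepoint to $x$, and a path $u'$ in $\TT_{\eta'}$ from $x$ to its basepoint. Joining them by the standard short path of Lagrangian planes at $x$ gives an element $g(x)=g(u,x,u')\in G_I$.

Let $\phi$ have inputs $x_1,\dots,x_d$ and output $y$, and choose the paths to fit together along $\partial\phi$. The formula for the Maslov index then reads
\begin{equation}\label{eq:grading}
g(x_1)\cdots g(x_d)=\lambda^{\ind\phi-2n_z(\phi)}g(y).
\end{equation}
In particular, $\CFm(\eta,\eta')$ is graded by $P(\eta)\backslash G_I/P(\eta')$, with $U$ in degree $\lambda^{-2}$. The $\lambda$-orbits are the $\SpinC$ structures, and within each orbit this is the relative Maslov grading.

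Removing the unused disks and arcs does not change the homotopy type of $\Sigma_I\setminus z$. So adding a point of $A_j$ with a tangent line parallel to $a_j$, for each $j\in K$, gives an injection $G_I\times\ZZ^K\to G_{I\cup K}$. Write $\langle a_K\rangle$ for the image of $\ZZ^K$. Then $P(S\eta)=P(\eta)\times\langle a_K\rangle$. Also $g(Sx)=g(x)$, since the short path at $\theta^+$ is a small rotation. Define a right $G$-set and a left $G$-set by
\[
\mathcal S_A=P(\alpha)\backslash G_{I_1}/\langle a_{I_1}\rangle,\qquad
\mathcal S_D=\langle a_{I_2}\rangle\backslash G_{I_2}/P(\beta),
\]
where $(I_1,\alpha)$ and $(I_2,\beta)$ represent $Y_1$ and $Y_2$.

\begin{lemma}\label{lem:sets}
For a move from $\beta$ to $\beta^+$, right multiplication by $g(\Theta)$ induces an isomorphism between the $G$-sets $\mathcal S_D$. The same holds for $\mathcal S_A$, with left multiplication. If $I_1\cap I_2=\emptyset$, multiplication identifies $\mathcal S=\mathcal S_A\times_G\mathcal S_D$ with the grading set of $\CFm(S\alpha,S\beta)$.
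\end{lemma}
\begin{proof}
Let $P=P(S\beta)$ and $P'=g(\Theta)P(\beta^+)g(\Theta)^{-1}$. Since $\Theta$ lies in a torsion $\SpinC$ structure, $\lambda$ acts freely on its orbit. So $P\cap P'$ maps onto the intersection of the images of $P$ and $P'$ in homology. For a move with $K=\emptyset$, this gives $P=P'$.

For $K=\{j\}$, the subgroup $G_I\times\langle a_j\rangle$ is the kernel of the intersection number with $a_j$. The group $P'$ contains an element with intersection number one, given by the curve $b$ of Lemma~\ref{lem:cancel}. Its intersection with the kernel is $P\cap P'$, which together with $a_j$ generates $P$. Hence $\langle a_j\rangle\backslash G_{I\cup K}/P'=G_I/P(\beta)$. Dividing by $\langle a_I\rangle$ proves the first claim, and the second is symmetric.

Comparing central extensions shows that $G_{I_1}\times_GG_{I_2}\to G_{I_1\cup I_2}$ is a bijection. The last claim follows, because $\langle a_{I_2}\rangle$ commutes with $G_{I_1}$ and $\langle a_{I_1}\rangle$ commutes with $G_{I_2}$.
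\end{proof}

\subsection{The graded pairing theorem}
Let $\Gamma\subset G$ be a normal subgroup of finite index $m$. Give each $\TT_{\gamma_t}$ the local system $E$ with fiber $\FF[H_1(\TT_{\gamma_t};\ZZ/m)]$, and give $\TT_{S\gamma_t}$ its pullback. Keep trivial coefficients on $\alpha$ and $\beta$. Repeating the definitions of Section~\ref{sec:modules} gives a category $\cO^\Gamma$ and modules $N^\Gamma$ and $M^\Gamma$.

Concretely, $\hom(s,t)$ now has a basis of triples $(u,x,u')$, with the paths taken modulo $m$. A polygon is counted when its boundary arcs agree with the given paths modulo $m$. By \eqref{eq:grading}, $\cO^\Gamma$ is graded by $G/\Gamma$. The modules are graded by $\mathcal S_A/\Gamma$ and $\Gamma\backslash\mathcal S_D$, since loops along the circles $a_j$ commute with $G$. Their bar complex, with a shift by $\lambda$ for each morphism, is graded by
\[
\mathcal S^\Gamma=(\mathcal S_A/\Gamma)\times_{G/\Gamma}(\Gamma\backslash\mathcal S_D).
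\]
This is a quotient of $\mathcal S$, so it also grades $\CFm(Y)$.

\begin{theorem}\label{thm:graded}
The grading sets and the graded modules $N^\Gamma$ and $M^\Gamma$ are invariants of $Y_1$ and $Y_2$, up to isomorphisms of $G$-sets and graded quasi-isomorphisms covering them. There is an $\mathcal S^\Gamma$-graded chain map
\[
N^\Gamma\otimes_{\cO^\Gamma}M^\Gamma\to\CFm(Y)
\]
which is a quasi-isomorphism after the source is $U$-adically completed over each $\lambda$-orbit. As $\Gamma$ varies, these complexes determine $\HFm(Y)$ as an $\mathcal S$-graded $R$-module.
\end{theorem}
\begin{proof}
Local systems only add weights that depend on the class of a polygon. Proposition~\ref{prop:handles} holds class by class. The proofs of (F2), (F3) and Lemma~\ref{lem:cancel} are unchanged when the other attaching set $\delta$ carries a local system. So the proof of Theorem~\ref{thm:invariance} applies, and so does the construction of $\Psi_\beta$. Every term in these maps comes from a composite polygon, to which \eqref{eq:grading} applies. With Lemma~\ref{lem:sets}, this shows that the maps are homogeneous.

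To see that $\Psi_\beta$ is a quasi-isomorphism modulo $U$, enlarge $\cO^\Gamma$ to a category $\cO^+$. Do this by interleaving a second sequence of translates of the $\eta_i$, with trivial coefficients. Using the new objects to form the telescopes, the proof of Theorem~\ref{thm:bar} applies to $\cO^+$. So it suffices to show that the inclusion
\[
\iota\colon N\otimes_{\cO^\Gamma}M\to N\otimes_{\cO^+}M
\]
is a quasi-isomorphism modulo $U$. By the second assertion of Theorem~\ref{thm:bar}, we may assume that $M=M_{\eta_i}$.

Set $U=0$, and let $\Lambda=\FF[\pi_1\TT_{\eta_i}]=\FF[Z_1^{\pm1},\dots,Z_k^{\pm1}]$. Let $C$ be the cone of $\iota$ when $\eta_i$ is given the local system $\Lambda$. It is a free differential $\Lambda$-module, and the cone for any other local system $W$ is $C\otimes_\Lambda W$. We must show that $C\otimes_\Lambda\FF$ is acyclic.

Take first $W=E$. Small translates carrying the same local system are isomorphic, by the top generator together with the identity map of the fibers. So over either category, $M$ is equivalent to the telescope on the objects $(\gamma_t,E)$ with $t\equiv i$. By \eqref{eq:telescope}, $C\otimes_\Lambda E$ is acyclic.

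Let $\mathcal K$ and $\mathcal K'$ be the Koszul complexes of the sequences $(Z_h^m-1)_h$ and $(Z_h-1)_h$. They are finite free resolutions of $E$ and of $\FF$. So $C\otimes\mathcal K$ is acyclic, and hence so is $C\otimes\mathcal K\otimes\mathcal K'$. The latter is quasi-isomorphic to $(C\otimes_\Lambda\FF)\otimes\mathcal K$, which is a direct sum of $2^k$ copies of $C\otimes_\Lambda\FF$. Thus $\Psi_\beta$ is a quasi-isomorphism modulo $U$. Since the complexes are free over $R$, it is a quasi-isomorphism after completion.

Finally, $\mathcal S$ is a disjoint union of double coset spaces of the finitely generated nilpotent group $G$. Double cosets in such a group are closed in the profinite topology \cite{LW}. So any finite subset of $\mathcal S$ injects into $\mathcal S^\Gamma$ for some $\Gamma$. The module $\HFm(Y)$ is a finite direct sum of cyclic modules with homogeneous generators. Its $\mathcal S^\Gamma$-graded isomorphism type determines the list of these cyclic modules and the images of their gradings in $\mathcal S^\Gamma$. Knowing this for every $\Gamma$ determines their gradings in $\mathcal S$.
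\end{proof}

\end{document}
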